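\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\bH}{\mathbf H}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}

\title[Ratios and zeros of Dirichlet $L$-functions]{On the ratios conjecture and the
GUE hypothesis for Dirichlet $L$-functions over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For almost all prime moduli in $\F_q[T]$ we prove the ratios conjecture for Dirichlet
$L$-functions, and we show that the zeros of almost all of these $L$-functions have the
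GUE correlations of any given order, for any given Fourier support. The field $\F_q$ is
fixed, with $q$ odd and large in terms of the number of factors, the order and the support.
\end{abstract}

\maketitle

\section{Introduction}

Much of the interest in characteristic polynomials of random unitary matrices comes from two
conjectures about $L$-functions. The first is the GUE hypothesis of Montgomery \cite{Mo}:
the zeros of an $L$-function have the same correlations as the eigenvalues of a large random
matrix. The second is the ratios conjecture of Conrey, Farmer and Zirnbauer \cite{CFZ}: the
average of a ratio of $L$-functions is obtained by inserting an Euler product into each term
of the corresponding average over a classical group. The matrix formula has several proofs,
among them those of Conrey, Forrester and Snaith \cite{CFS} and of Bump and Gamburd
\cite{BG}. The arithmetic results are confined to test functions whose Fourier transforms
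have small support; see Montgomery \cite{Mo}, Rudnick and Sarnak \cite{RS} and Chandee and
Lee \cite{CL}. For the pair correlation of Dirichlet $L$-functions, averaged over the
character and the modulus, Chandee, Lee, Liu and Radziwi\l\l\ \cite{CLLR} reach the support
$(-2,2)$ under GRH.

Over $\F_q[T]$ the random matrix laws are known in the limit $q\to\infty$ with the degree of
the conductor fixed. This is due to Katz and Sarnak \cite{KS} and, for the characters to a
squarefree modulus, to Katz \cite{Ka13}; Keating and Rudnick \cite{KR} deduced the variance
of primes in progressions in that limit. The analogue of the classical problem is the
opposite limit, in which $q$ is fixed. There the zeros for prime moduli were studied, for
restricted test functions, by Andrade, Miller, Pratt and Trinh \cite{AMPT}. Sawin \cite{Sa20}
reduced the moment conjecture in a unitary family to a hypothesis of cancellation for Schur
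functions of large weight. For quadratic characters such cancellation follows from the work
of Bergstr\"om, Diaconu, Petersen and Westerland \cite{BDPW} and Miller, Patzt, Petersen and
Randal-Williams \cite{MPPRW}, and Wang \cite{Wa} deduced the ratios conjecture and the
one-level density in that family for large fixed $q$. An extension of \cite{BDPW,MPPRW} to
characters of any fixed order is announced in \cite{DIPP}. The approach in \cite{MPPRW} is
based on homological stability for the braid group and for an arithmetic quotient of it. It
does not apply to the characters modulo a prime, which have unbounded order and are not
parametrized by a variety.

In this paper we prove both conjectures for the characters modulo a prime $Q$, in a range
that grows without bound with $q$. Let $q\geqslant C_0^k$ be odd, where $C_0$ is an absolute
constant, and let $n=\deg Q\to\infty$. We exclude at most $q^{(1-\delta)n}$ primes, where
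$\delta>0$ is absolute. For every other $Q$, the ratios conjecture with up to $k$ factors of
each kind holds with a power saving, at any fixed distance of the denominators from the
critical line (Theorem \ref{t:ratios}). For almost all $\chi$ modulo $Q$, the $r$-level
correlation of the zeros of the single function $L(s,\chi)$ is that of the GUE, for Fourier
support $[-\sigma,\sigma]^{r-1}$ with $2r\sigma\leqslant k$ (Theorem \ref{t:gue}). Hooley's
conjecture holds for the primes of degree between $n$ and $kn$ (Corollary \ref{c:hooley}).
We do not obtain all orders and all supports for a single $q$.

All of this follows from one estimate (Theorem \ref{t:main}) for the averages of irreducible
characters of the unitary group. Its source is a vanishing theorem for the cohomology of the
pure braid group (Theorem \ref{t:van}), which is uniform in the highest weight. We prove it
by moving the Dirichlet character in a complex torus until many of its local components
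become trivial. The monodromy is then triangular, and can be treated by Lie algebra
cohomology. Section \ref{s:2} recalls what we need about symmetric functions, $L$-functions
and configuration spaces. The pure braid group is considered in Section \ref{s:3}, averages
of Schur functions in Section \ref{s:4}, and ratios, zeros and primes in Section \ref{s:5}.

\section{Review of symmetric functions and $L$-functions}\label{s:2}

Throughout, $C$ is an absolute constant which may change from line to line, and
$N\in\{n-1,n-2\}$.

\subsection{Rational Schur functions}
We follow the notation of \cite{Mac}. A dominant weight of $\GL(N)$ is written
$\lambda=[\alpha;\beta]$, where the partitions $\alpha$ and $\beta$ list its positive entries
and the absolute values of its negative entries. We put $\|\lambda\|=|\alpha|+|\beta|$. The
corresponding irreducible representation of $\GL(E)$ is $E_\lambda$, and its character is
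$s_\lambda$.

If $X=y-x$ is a formal difference of two sets of variables, put
\[\Omega[X]=\sum_m h_m[X]=\prod(1-x_i)\Big/\prod(1-y_i).\]
The Cauchy identity reads $\Omega[XY]=\sum s_\alpha[X]s_\alpha[Y]$. Up to signs the
$s_\alpha[y-x]$ are the Littlewood--Schur functions of \cite{BG}. They vanish if $x$ and $y$
have at most $k$ variables each and $\alpha_{k+1}>k$. Koike \cite{Koi} showed that
\begin{equation}\label{e:koike}
s_{[\alpha;\beta]}(g)=\sum_\gamma(-1)^{|\gamma|}s_{\alpha/\gamma}(g)\,s_{\beta/\gamma'}(g^{-1})
\end{equation}
when $l(\alpha)+l(\beta)\leqslant N$. Taking this as a definition for all $\alpha,\beta$, we have
\begin{equation}\label{e:gen}
\Omega[Xg+X'g^{-1}]=\Omega[XX']\sum_{\alpha,\beta}s_\alpha[X]s_\beta[X']s_{[\alpha;\beta]}(g).
\end{equation}

Let $\mathcal D$ be the set of dominant weights with $\alpha_{k+1}\leqslant k$,
$\beta_{k+1}\leqslant k$ and $\|\lambda\|\leqslant3kn$. It has at most $C^{kn}$ elements. Let
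$\mathcal P$ be the span of the $s_\lambda$ with $\lambda\in\mathcal D$. By a
\emph{$k$-product} we mean a symmetric function $h_{a_1}e_{b_1}\cdots h_{a_k}e_{b_k}$.

\begin{lemma}\label{l:prod}
\textup{(i)} If $\alpha_{k+1}\leqslant k$, then $s_\alpha$ is a signed sum of at most
$4^{|\alpha|}$ $k$-products.

\textup{(ii)} If $\lambda\in\mathcal D$, then $s_\lambda(g)$ is a signed sum of at most
$C^{\|\lambda\|}$ terms $f_1(g)f_2(g^{-1})$, where $f_1,f_2$ are $k$-products of total degree
at most $\|\lambda\|$.

\textup{(iii)} Every such term of total degree at most $3kn$ lies in $\mathcal P$.
\end{lemma}

\begin{proof}
By Giambelli's formula, $s_\alpha$ is a determinant of order
$a\leqslant\min(k,|\alpha|^{1/2})$ in the hook functions
$s_{(i|j)}=\sum_{l=0}^j(-1)^lh_{i+1+l}e_{j-l}$. Both $a!$ and the product of the numbers $j+1$
are at most $2^{|\alpha|}$. This gives (i). Part (ii) follows from (i), \eqref{e:koike} and
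the bound $c^\alpha_{\gamma\mu}\leqslant2^{|\alpha|}$. By Pieri's formula a $k$-product
involves only $s_\alpha$ with $\alpha_{k+1}\leqslant k$. Every constituent
$[\tilde\alpha;\tilde\beta]$ of $s_\alpha(g)s_\beta(g^{-1})$ has $\tilde\alpha\subseteq\alpha$
and $\tilde\beta\subseteq\beta$, and (iii) follows.
\end{proof}

\subsection{Ratios on the unitary group}
Let
\begin{equation}\label{e:R}
R(g)=\frac{\prod_{i=1}^a\det(I-x_ig)\prod_{i=a+1}^{a+b}\det(I-x_i^{-1}g^{-1})}
{\prod_i\det(I-y_ig)\prod_i\det(I-z_ig^{-1})},
\end{equation}
where $|y_i|,|z_i|<1$. For a subset $S\subseteq\{1,\dots,a+b\}$ with $a$ elements put
\[X_S=y-(x_i)_{i\in S},\qquad X_S'=z-(x_i^{-1})_{i\notin S},\qquad
\omega_S=\frac{x_1\cdots x_a}{\prod_{i\in S}x_i}.\]
If $y$ and $z$ have at most $N$ variables each, then \cite[Theorem 3]{BG} states that
\begin{equation}\label{e:BG}
\int_{U(N)}R(g)\,dg=\sum_S\omega_S^N\,\Omega[X_SX_S'].
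\end{equation}

\subsection{Connection with $L$-functions}
Let $Q\in\F_q[T]$ be a monic prime of degree $n$. A character $\chi$ modulo $Q$ is
\emph{even} if it is trivial on $\F_q^\times$, and \emph{odd} otherwise. We put $\kappa=1$ in
the first case and $\kappa=0$ in the second. The two parities are treated separately, and
$\sum_\chi$ and $\E_\chi$ denote the sum and the mean over the nontrivial characters of the
chosen parity. By Weil's theorem there is a conjugacy class $\Theta_\chi$ in $U(N)$, with
$N=n-1-\kappa$, such that
\begin{equation}\label{e:L}
\mathcal L(x,\chi):=(1-x/\sqrt q)^{-\kappa}\sum_{f\text{ monic}}\chi(f)(x/\sqrt q)^{\deg f}
=\det(I-x\Theta_\chi).
\end{equation}
This is the completed $L$-function in the variable $x=q^{1/2-s}$. Since
$\Theta_{\bar\chi}=\Theta_\chi^{-1}$, the quantity $R(\Theta_\chi)$ is a ratio of completed
$L$-functions.

The numbers $(-1)^de_d(\Theta_\chi)$ and $h_d(\Theta_\chi)$ are the coefficients of
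$\mathcal L$ and $1/\mathcal L$. By Lemma \ref{l:prod}, if $\lambda\in\mathcal D$ then
$s_\lambda(\Theta_\chi)$ is a signed sum of at most $C^{\|\lambda\|}$ expressions
\begin{equation}\label{e:dir}
q^{-d/2}\sum_{f_1,\dots,f_{4k}}\ \prod_{i\text{ odd}}\mu(f_i)\ \chi(F_1)\bar\chi(F_2),
\end{equation}
where $F_1=f_1\cdots f_{2k}$ and $F_2=f_{2k+1}\cdots f_{4k}$. Here the $f_i$ are monic of
prescribed degrees with $\sum\deg f_i\leqslant d\leqslant\|\lambda\|$. The signs and degrees
do not depend on $q$, $Q$ or $\chi$.

\subsection{Configuration spaces}
Let $\Sigma$ be the complement of a finite set in $\C$. We write
$\Conf_S(\Sigma)\subseteq\Sigma^S$ for the space of distinct points indexed by $S$, and
$\Conf_S=\Conf_S(\C)$.

A \emph{cube} is a family of complexes $Y(S)$, $S\subseteq D$, with compatible maps
$Y(S)\to Y(S')$ for $S\subseteq S'$. For $I\subseteq D$, its \emph{total cone} $Y^I$ is the
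total complex $\bigoplus_{S\subseteq I}Y(S)[|I|-|S|]$. By induction on $|D|$, the complex
$Y(D)$ is an iterated extension of the $Y^I$, $I\subseteq D$.

\begin{lemma}\label{l:conf}
Let $\mathcal F_j$ $(j\in I)$ be local systems on $\Sigma$, possibly of infinite rank, and
put $Y(S)=R\Gamma(\Conf_S(\Sigma),\boxtimes_{j\in S}\mathcal F_j)$.

\textup{(i)} If $H^0(\Sigma,\mathcal F_j)=0$ for all $j$, then $H^p(Y(I))=0$ for $p<|I|/2$.

\textup{(ii)} If $H^0(\Sigma,\mathcal F_j)=\C$ for all $j$, so that pullback makes $Y$ a
cube, then $H^p(Y^I)=0$ for $p<|I|/2$.
\end{lemma}

\begin{proof}
We use the Leray spectral sequence of $\Conf_S(\Sigma)\to\Sigma^S$, as described by Totaro
\cite{To}. Its $E_2$ term is a direct sum, over the set partitions of $S$, of tensor products
over the blocks. A block $b$ contributes $(|b|-1)!$ copies of
$H^*(\Sigma,\bigotimes_{j\in b}\mathcal F_j)$, with degree raised by $|b|-1$. In case (i)
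each block therefore has degree at least $\max(1,|b|-1)\geqslant|b|/2$. In case (ii) the maps
of the cube act on $E_2$ by adjoining singleton blocks carrying $H^0$. The total cone retains
only the summands for $S=I$ in which every singleton carries $H^1$, and the same bound applies.
\end{proof}

\section{Pure braid group}\label{s:3}

Let $[n]=\{1,\dots,n\}$. Put $\Pi=[n]\cup\{\infty\}$ if $\kappa=0$ and $\Pi=[n]$ if
$\kappa=1$. Let $\T$ be the torus of all $t\in(\C^\times)^\Pi$ with $\prod t_j=1$, and let
$\T^\circ$ be the open set where every $t_j\neq1$. For $\theta\in\Conf_{[n]}$ and
$S\subseteq\Pi$ write $\theta_S=\{\theta_j:j\in S\}$, where $\theta_\infty=\infty$.

Given $t\in\T$, let $\mathcal K$ be the rank one local system in the variables $(\theta,x)$
with monodromy $t_j$ around $x=\theta_j$ and trivial monodromy around $\theta_i=\theta_j$.
For $t\in\T^\circ$ the spaces $H^1(\PP^1-\theta_\Pi,\mathcal K)$ form a local system $V(t)$
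of rank $N$ on $\Conf_{[n]}$. This is the Gassner representation of the pure braid group. The
whole of this section is devoted to the following result.

\begin{theorem}\label{t:van}
Let $u=\lfloor n/200\rfloor\geqslant1$, and let $\lambda$ be any dominant weight with
$\|\lambda\|\geqslant n/4$. Let $Z\subseteq\T\times\T$ be a coset of a subtorus of
codimension at most $u$ which meets $\T^\circ\times\T^\circ$. Then for $(t,t')$ in a dense
open subset of $Z$ we have
\[H^p(\Conf_{[n]},V(t)_\lambda\otimes V(t')_\lambda)=0\qquad(p\leqslant u).\]
\end{theorem}

\subsection{Degeneration}
Poincar\'e duality gives $V(t)^*=V(t^{-1})$. We may therefore interchange $\alpha$ and
$\beta$, and assume that we are in one of the following cases.

\emph{Case 1:} $l(\alpha)\geqslant30u$.

\emph{Case 2:} $l(\alpha),l(\beta)<30u$ and $|\alpha|\geqslant25u$.

The coset $Z$ projects onto the torus of some $2n-u-2$ of the coordinates $t_j,t_j'$ with
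$j\in[n]$. So we may prescribe $(t_j,t_j')$ freely for $n-u-2\geqslant135u$ indices $j$.
Among these indices choose disjoint sets $A,B,G$, of sizes $0,15u,45u$ in Case 1 and
$45u,45u,45u$ in Case 2. Choose a point of $Z$ with
\begin{equation}\label{e:special}
(t_j,t'_j)=(1,1)\quad(j\in A\cup B),\qquad(t_j,t'_j)=(2,3)\quad(j\in G).
\end{equation}

For any $t\neq1$, let $E(t)$ be the first cohomology of $\PP^1-\theta_\Pi$ with coefficients
in $\mathcal K$, relative to small circles around the points of $\theta_B$. The other
cohomology groups of this pair vanish. Hence the $E(t)$ form an algebraic family of
representations of the pure braid group over $\T-\{1\}$, equal to $V(t)$ over $\T^\circ$. By
semicontinuity it is enough to prove that
\begin{equation}\label{e:goal}
H^p(\Conf_{[n]},M)=0\quad(p\leqslant u),\qquad M=E(t)_\lambda\otimes E(t')_\lambda,
\end{equation}
at the point \eqref{e:special}, which we now fix.

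Write $\Pi=B\sqcup\Pi_1\sqcup\Pi_0$, where $\Pi_1=\{j:t_j\neq1\}$. Thus $G\subseteq\Pi_1$ and
$A\subseteq\Pi_0$. For $j\notin\Pi_1$ let $K_j$ be the fibre of $\mathcal K$ at $x=\theta_j$,
and put $K_S=\bigoplus_{j\in S}K_j$. By excision
$E=E(t)=H^1(\PP^1-\theta_{\Pi-B},\theta_B;\mathcal K)$. The sequence of the pair and the
Gysin sequence give a filtration of $E$ whose successive quotients, beginning with the
subspace, are
\[K_B,\qquad V=H^1(\PP^1-\theta_{\Pi_1},\mathcal K),\qquad K_{\Pi_0}.\]
The monodromy lies in the algebraic group $H$ preserving this filtration and each line $K_j$.

For $J\subseteq A\cup B$ put $J_A=J\cap A$, $J_B=J\cap B$ and
$E^J=\ker(E\to K_{J_A})/K_{J_B}$. This is the local system obtained by the same construction
after deleting the points $\theta_J$, so it comes from $\Conf_{[n]-J}$. Let $H_J$ be the
kernel of the action of $H$ on $E^J$. After splitting the filtration, $H_J$ is the semidirect
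product of the torus $(\C^\times)^J$ with a unipotent group $U_J$, whose Lie algebra is
\begin{equation}\label{e:lie}
\mathfrak u_J=\Hom(K_{J_A},V\oplus K_B)+\Hom(V\oplus K_{\Pi_0},K_{J_B}).
\end{equation}
If $J\subseteq A$ or $J\subseteq B$, then $H_J$ is the direct product of the groups
$H_j=H_{\{j\}}$, $j\in J$. We make the same definitions for $t'$, and put $\bH=H\times H'$
and $\bH_J=H_J\times H_J'$.

\begin{lemma}\label{l:dense}
Let $D$ be $A$ or $B$. Fix the $\theta_j$ with $j\notin D$, and let $\Sigma$ be their
complement in $\C$. The monodromy $\pi_1(\Conf_D(\Sigma))\to\prod_{j\in D}\bH_j$ is induced by
homomorphisms $\pi_1(\Sigma)\to\bH_j$, and each of these has Zariski dense image.
\end{lemma}

\begin{proof}
The $j$-th component of the monodromy is determined by the action on $E^{D-j}$ and
$E'^{D-j}$, which do not involve the other points of $\theta_D$. This gives the first
assertion.

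Let $D=B$ and $\pi=\pi_1(\PP^1-\theta_{\Pi-B},\theta_j)$, a quotient of $\pi_1(\Sigma)$. Then
$E^{B-j}$ is the space of cocycles $\phi:\pi\to K_j$, with the coboundaries as its
distinguished line. An element $\gamma\in\pi$ acts by adding to $\phi$ the coboundary of
$\phi(\gamma)$. A cocycle that vanishes on $[\pi,\pi]$ is a coboundary, since a nontrivial
character of an abelian group has no cohomology. So the commutator subgroup has dense image
in $U_j$, and likewise in $U_j'$. A loop around a point of $\theta_G$ maps to
$(2,3)\in(\C^\times)^2$, which generates a dense subgroup. This torus acts on $U_j$ and $U_j'$
by different characters. Hence the closure of the image contains $U_j\times U_j'$, and it is
all of $\bH_j$.

By Poincar\'e duality $E^*$ is given by the same construction for $t^{-1}$, with $B$ and
$\Pi_0$ interchanged. The same argument therefore applies to $D=A$.
\end{proof}

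\subsection{Reduction to algebraic groups}
The next lemma allows us to replace most of the points of $A\cup B$ by the groups $\bH_j$.
Cohomology of algebraic groups means rational cohomology \cite{Ja}.

\begin{lemma}\label{l:red}
Suppose that whenever $|B-J_B|\leqslant2u$ and $|A-J_A|\leqslant6u$ we have
\begin{equation}\label{e:red}
H^i\big(\Conf_{[n]-J},H^p(\bH_J,M)\big)=0\qquad(i+p\leqslant9u).
\end{equation}
Then \eqref{e:goal} holds.
\end{lemma}

\begin{proof}
Let $M\to\mathcal I^\bullet$ be a resolution by injective rational $\bH$-modules. Recall from
\cite[I.3--I.6]{Ja} that injective modules are the summands of direct sums of copies of the
coordinate ring. They remain injective on restriction to a closed normal subgroup, and their
invariants under that subgroup are injective for the quotient. Put
\[\mathcal C(J)=R\Gamma\big(\Conf_{[n]-J},(\mathcal I^\bullet)^{\bH_J}\big),\]
computed with singular cochains. Then $\mathcal C(\varnothing)$ computes the groups
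\eqref{e:goal}, and \eqref{e:red} implies that $\mathcal C(J)$ is acyclic in degrees
$\leqslant9u$.

Pullback makes $Y(S)=\mathcal C(B-S)$, $S\subseteq B$, a cube. We claim that $H^p(Y^I)=0$ for
$p<|I|/2$. It suffices to check this on the fibres over $\Conf_{[n]-B}$, and for one term
$\mathcal I$ of the resolution. As an $\bH_I$-module, $\mathcal I^{\bH_{B-I}}$ is a summand
of a sum of copies of $\bigotimes_{j\in I}\C[\bH_j]$. The invariants of $\bH_{I-S}$ in this
tensor product are $\bigotimes_{j\in S}\C[\bH_j]$. By Lemma \ref{l:dense} we are reduced to
the cube of Lemma \ref{l:conf}(ii) with $\mathcal F_j=\C[\bH_j]$, and the claim follows.

If $|I|\leqslant2u$, then $H^p(Y^I)$ is built from the groups $H^{p+|I|-|S|}(Y(S))$ with
$S\subseteq I$. Since $Y(B)$ is an iterated extension of the $Y^I$, it is acyclic in degrees
$\leqslant u$ provided that $Y(S)$ is acyclic in degrees $\leqslant3u$ for all
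$|S|\leqslant2u$. Fix such an $S$ and put $J_B=B-S$. Now repeat the argument for the cube
$S'\mapsto\mathcal C(J_B\cup(A-S'))$, $S'\subseteq A$, with the group $\bH/\bH_{J_B}$ and with
$3u$ in place of $u$. What is then needed is acyclicity in degrees $\leqslant9u$ for
$|S'|\leqslant6u$, and this is our hypothesis.
\end{proof}

\subsection{Lie algebra cohomology}
From now on $J$ is as in Lemma \ref{l:red}. We have
\begin{equation}\label{e:kun}
H^*(\bH_J,M)=H^*(H_J,E_\lambda)\otimes H^*(H'_J,E'_\lambda),
\end{equation}
and $H^*(H_J,E_\lambda)$ is the space of invariants of $(\C^\times)^J$ in
$H^*(U_J,E_\lambda)$.

\begin{lemma}\label{l:case1}
In Case 1, $H^p(H_J,E_\lambda)=0$ for $p\leqslant9u$.
\end{lemma}

\begin{proof}
Here $J\subseteq B$, and $U_J$ is the unipotent radical of the stabilizer of $K_J$ in
$\GL(K_J\oplus V\oplus K_{\Pi_0})$. By the branching rule, each constituent $\mu$ of the
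restriction of $E_\lambda$ to this group has $\mu_s\geqslant\lambda_{s+|B-J|}$. Thus
$\mu_s\geqslant1$ for $s\leqslant|J|+9u$. By Kostant's theorem \cite{Kos}, the cohomology of
$U_J$ in degree $p$ with coefficients in this constituent has one summand for each sequence
$s_1<\dots<s_{|J|}$ with $\sum(s_i-i)=p$. The centre of $\GL(K_J)$ acts on it with weight
$\sum\mu_{s_i}-p$. As $s_i\leqslant|J|+p$, this weight is at least
$|J|-p\geqslant13u-9u>0$. So the torus has no invariants.
\end{proof}

This proves Theorem \ref{t:van} in Case 1. In Case 2 the cohomology need not vanish, but we
can locate its weights. Let $\Gamma=\C^\times\times\GL(V)\subseteq H$, where $\C^\times$ acts
by scalars on $K_B$.

\begin{lemma}\label{l:case2}
In Case 2, let $p\leqslant9u$. On every irreducible $\Gamma$-constituent of
$H^p(U_J,E_\lambda)$ the group $\C^\times$ acts with weight at least $|\alpha|-p$, and
$\GL(V)$ acts by a summand of a tensor product of at most $p$ copies of $V$ or $V^*$.
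\end{lemma}

\begin{proof}
Let $\Phi$ be the variety of flags $\mathcal S\subseteq\mathcal T\subseteq E$ with
$\dim\mathcal S=l(\beta)$ and $\operatorname{codim}\mathcal T=l(\alpha)$. By the Borel--Weil
theorem, the bundle $\mathcal E=(E/\mathcal T)_\alpha\otimes(\mathcal S^*)_\beta$ has
$R\Gamma(\Phi,\mathcal E)=E_\lambda$. Let $\Phi^\circ$ be the $H$-stable open set where
$\mathcal S\to K_{J_A}$ is injective and $K_{J_B}\to E/\mathcal T$ is surjective. Its
complement has codimension at least
\[\min\big(|J_A|-l(\beta),\,|J_B|-l(\alpha)\big)+1>9u.\]
Local cohomology vanishes below the codimension. Hence $H^p(U_J,E_\lambda)$ injects into the
equivariant cohomology $H^p_{U_J}(\Phi^\circ,\mathcal E)$.

Send a flag in $\Phi^\circ$ to $(\mathcal S_0,\mathcal T_0)$, where $\mathcal S_0$ is the
image of $\mathcal S$ in $K_{\Pi_0}$ and $\mathcal T_0=\mathcal T\cap K_B$. This
$U_J$-invariant map makes $\Phi^\circ$ a bundle of affine spaces over an open subset $Y$ of a
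product of two Grassmannians. It has the section
\[s(\mathcal S_0,\mathcal T_0)=(\mathcal S_0,\ \mathcal T_0\oplus V\oplus K_{\Pi_0}).\]

The group $U_J$ is transitive on the fibres. Indeed, $\mathcal S$ is the graph of a map
$\mathcal S_0\to V\oplus K_B$. Since $\mathcal S_0$ injects into $K_{J_A}$, the first summand
of \eqref{e:lie} lets us arrange that $\mathcal S=\mathcal S_0$. Then $\mathcal T$ is the
kernel of a map $E\to K_B/\mathcal T_0$ which extends the projection and kills
$\mathcal S_0$. Its restriction to $V\oplus K_{\Pi_0}$ lifts to a map $\xi$ into $K_{J_B}$
which kills $\mathcal S_0$. The element $1+\xi\in U_J$ carries the flag to
$s(\mathcal S_0,\mathcal T_0)$.

The stabilizers along $s$ thus form a smooth unipotent group scheme over $Y$, whose Lie
algebra is a subbundle $\mathfrak v\subseteq\mathfrak u_J\otimes\mathcal O_Y$. By Shapiro's
lemma, $H^*_{U_J}(\Phi^\circ,\mathcal E)$ is the hypercohomology on $Y$ of the
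Chevalley--Eilenberg complex $\bigwedge^\bullet\mathfrak v^*\otimes s^*\mathcal E$. All of
this is equivariant for $\Gamma$, which fixes the section pointwise. On $s^*\mathcal E$ the
group $\C^\times$ acts with weight $|\alpha|$ and $\GL(V)$ acts trivially. In degree $p$ only
the $\bigwedge^i\mathfrak v^*$ with $i\leqslant p$ contribute, and they are quotients of
$\bigwedge^i\mathfrak u_J^*\otimes\mathcal O_Y$. By \eqref{e:lie}, $\mathfrak u_J^*$ is a sum
of copies of $\C$, $V$ and $V^*$, each of weight $0$ or $-1$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:van} in Case 2]
We verify \eqref{e:red} for each composition factor of the $\bH$-module $H^p(\bH_J,M)$. By
\eqref{e:kun} and Lemma \ref{l:case2}, such a factor is a direct summand of a local system
\[\mathcal V=V_1\otimes\dots\otimes V_d\otimes\bigotimes_{j\notin J\cup\Pi_1}K_j^{\nu_j}
\otimes\bigotimes_{j\notin J\cup\Pi'_1}K_j'^{\,\nu'_j},\]
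where each $V_l$ is one of $V,V^*,V',V'^*$, and
\[d\leqslant9u,\qquad\sum_{j\in B-J}\nu_j\geqslant|\alpha|-9u\geqslant16u.\]
Each $V_l$ is the only cohomology group of $\mathcal K^{\pm1}$ or $\mathcal K'^{\pm1}$ on a
punctured sphere, with coordinate $x_l$ say. Therefore
$H^i(\Conf_{[n]-J},\mathcal V)=H^{i+d}(\mathcal X,\mathcal G)$, where $\mathcal X$ is the
smooth variety of all $(\theta,x_1,\dots,x_d)$ and $\mathcal G$ has rank one.

Stratify $\mathcal X$ by the coincidences among the $x_l$, the $\theta_j$ with $j\notin G$,
and $\infty$. Forgetting $\theta_G$ makes each stratum a fibre bundle with fibres
$\Conf_G(\Sigma)$. On a fibre, $\mathcal G=\boxtimes_G\mathcal F$ for a local system
$\mathcal F$ of rank one on $\Sigma$. For $j\in B-J$ the monodromy of $\mathcal F$ around
$\theta_j$ is $2^{c_j}3^{c_j'}$, where $c_j,c_j'$ are integers and $|c_j-\nu_j|$ is at most
the number of $x_l$ equal to $\theta_j$. Since $\sum c_j\geqslant16u-d>0$, the local system
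$\mathcal F$ is nontrivial.

By Lemma \ref{l:conf}(i), no stratum has cohomology in degrees below $|G|/2$. The strata are
smooth, so the Gysin sequences give the same conclusion for $\mathcal X$. Finally
$i+d\leqslant18u<|G|/2$, which proves \eqref{e:red}.
\end{proof}

\section{Averages of Schur functions}\label{s:4}

In this section we pass from Theorem \ref{t:van} to Dirichlet characters. Let
\[S_\lambda(q)=\sum_{Q}\Big(\sum_\chi s_\lambda(\Theta_\chi)\Big)^2,\]
where $Q$ runs over the monic primes of degree $n\geqslant200$. The inner sum is real, as one
sees on replacing $\chi$ by $\bar\chi$.

\subsection{Large fields}

\begin{proposition}\label{p:large}
If $\|\lambda\|\geqslant n/4$, then $S_\lambda(q)\ll_{n,\lambda}q^{3n-n/400}$ as $q\to\infty$.
\end{proposition}

\begin{proof}
Let $\mathcal U$ be the twisted form of $\Conf_{[n]}$ over $\F_q$ whose rational points are
the elements $\theta\in\F_{q^n}$ of degree $n$. If $Q(\theta)=0$, the characters modulo $Q$
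are $\chi(f)=\psi(f(\theta))$, where $\psi$ is a character of $\F_{q^n}^\times$. Hence
\begin{equation}\label{e:psi}
nS_\lambda(q)=\sum_{\psi,\psi'}\ \sum_{\theta\in\mathcal U(\F_q)}
s_\lambda(\Theta_\chi)s_\lambda(\Theta_{\chi'}).
\end{equation}
Pull back the Lang sheaf of $\psi$ by $(\theta,x)\mapsto x-\theta$. Geometrically the result
is the Kummer sheaf $\mathcal K$ attached to a torsion point $t\in\T^\circ$. This point
determines $\psi$, and with a suitable numbering it satisfies $t_{j+1}=t_j^q$, the indices
being taken modulo $n$. The sheaf $V(t)$ on $\mathcal U$ is lisse and pure of weight one, and
its Frobenius at $\theta$ has the eigenvalues of $\sqrt q\,\Theta_\chi$.

The sheaf $V(t)$ on $\Conf_{[n]}$ is defined and lisse over a ring of cyclotomic integers
localized at a prime dividing $q$. Moreover $\Conf_{[n]}$ is the complement of a relative
normal crossings divisor in a smooth proper scheme over $\mathbb Z$. So its cohomology with
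coefficients in $V(t)_\lambda\otimes V(t')_\lambda$, or in the dual, is the same as over $\C$;
see \cite[4.7]{Ka80}. Its total dimension is at most $n!$ times the rank.

Let $W\subseteq\T^\circ\times\T^\circ$ be the closed set where the dual of
$V(t)_\lambda\otimes V(t')_\lambda$ has cohomology in some degree $\leqslant u$. If
$(t,t')\notin W$, then Poincar\'e duality, the trace formula and Deligne's theorem \cite{De}
bound the inner sum in \eqref{e:psi} by $O_{n,\lambda}(q^{n-(u+1)/2})$.

By Laurent's theorem \cite{La}, the torsion points of $W$ lie in finitely many cosets of
subtori contained in the closure of $W$. These cosets do not depend on $q$. By Theorem
\ref{t:van}, applied to the dual weight, each has dimension $d\leqslant2n-u-1$. On a subtorus
of dimension $d$ choose $d$ coordinates which define an isogeny. The corresponding $d$
equations $t_j^q=t_{j+1}$ or $t_j'^q=t'_{j+1}$ have $|\det(qM_1-M_2)|=O(q^d)$ solutions on it
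when $q$ is large, where $M_1,M_2$ are fixed integer matrices and $\det M_1\neq0$. The same
bound holds on a coset. Thus $O_{n,\lambda}(q^{2n-u-1})$ pairs $(\psi,\psi')$ lie in $W$, and
each contributes $O_{n,\lambda}(q^n)$. Since $u+1>n/200$, the proposition follows.
\end{proof}

\subsection{Fixed fields}
We make the implied constant explicit by bounding the number of Frobenius eigenvalues in
$S_\lambda$; Katz's bounds for Betti numbers are used to the same end in \cite{Sa20}. The
M\"obius function is handled through Pellet's formula, as in \cite{SS}. The discriminant has
too large a degree for our purpose, so we replace it by a Gauss sum.

\begin{proposition}\label{p:fixed}
If $q$ is odd, $\lambda\in\mathcal D$ and $\|\lambda\|\geqslant n/4$, then
$S_\lambda(q)\leqslant C^{kn}q^{3n-n/400}$.
\end{proposition}

\begin{proof}
Let $e$ be a nontrivial additive character of $\F_q$, extended to $\F_{q^m}$ by the trace.
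Call a function of $m$ \emph{admissible} if it has the form
\[\tau^m\sum_{v\in\mathcal Y(\F_{q^m})}e(\phi(v)),\]
where $\tau\in\C$, $\phi$ is linear, and $\mathcal Y$ is defined over $\F_q$ by $O(kn)$
equations of degree at most $3$ in $O(kn)$ variables. By \cite[Theorem 12]{Ka01}, the sum of
the compactly supported Betti numbers of such an exponential sum is at most $C^{kn}$. An
admissible function is therefore a signed sum of at most $C^{kn}$ terms $\gamma^m$. We claim
that $nS_\lambda(q^m)$ is a signed sum of at most $C^{kn}$ admissible functions.

Expand both factors $s_\lambda$ by \eqref{e:dir}. By orthogonality,
$\sum_\chi\chi(F_1)\bar\chi(F_2)$ is a combination of the indicator functions of three
conditions modulo $Q$: that $F_1F_2$ is a unit; that moreover $F_1\equiv F_2$; and that
moreover $F_1\equiv cF_2$ for a scalar $c$. The coefficients are signed sums of at most $n$
powers of $q^m$. We then let $Q$ run over all monic polynomials of degree $n$, with the weight
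\[\mu(Q)^2\sum_{Q=Q_1Q_2}\mu(Q_1)\deg Q_2,\]
which is $n$ for primes and $0$ otherwise.

To express the congruences, introduce as new variables the quotient and remainder modulo $Q$
at each step of the multiplications $f_1f_2\cdots$, and the inverses of the two final
remainders. These variables are uniquely determined. There are $O(kn)$ of them, subject to
$O(kn)$ quadratic equations.

It remains to express $\mu(f)$, where $f$ is monic of degree $d\geqslant1$. The equation
$vf+wf'=1$, with $\deg v<d-1$ and $\deg w<d$, has one solution if $f$ is squarefree and none
otherwise. If $f$ is squarefree, then $(-1)^d\mu(f)$ is the quadratic character of the
discriminant of $f$. This discriminant is the determinant of the trace form of
$\F_{q^m}[T]/(f)$. Evaluating the quadratic Gauss sum, and using the Hasse--Davenport
relation, we get
\[\mu(f)=(-\mathfrak g)^{-md}\sum_{\deg h<d}e(\operatorname{Tr}h^2),\qquad
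\mathfrak g=\sum_{c\in\F_q}e(c^2).\]
Here $\operatorname{Tr}h^2$ is the coefficient of $T^{d-1}$ in the remainder of $h^2f'$
modulo $f$. So $\mu(f)$ costs $O(d)$ variables and $O(d)$ equations of degree at most $3$.
This proves the claim.

Thus $nS_\lambda(q^m)=\sum a_i\gamma_i^m$ for all $m\geqslant1$, with distinct $\gamma_i$ and
nonzero integers $a_i$ such that $\sum|a_i|\leqslant C^{kn}$. Letting $m\to\infty$ in
Proposition \ref{p:large} shows that every $|\gamma_i|\leqslant q^{3n-n/400}$. Now take $m=1$.
\end{proof}

\subsection{Small weights}
Let $\xi$ be the random completely multiplicative function whose values at the primes are
independent and uniform on the unit circle. Define $s_{[\alpha;\beta]}(\Theta_\xi)$ by
\eqref{e:koike}, taking the elementary symmetric functions of $g$ and $g^{-1}$ from the power
series $\mathcal L(x,\xi)$ and $\mathcal L(x,\bar\xi)$. Put
$c_\lambda=\E\,s_\lambda(\Theta_\xi)$ and
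\[\mathcal A(X,X')=\sum_{\alpha,\beta}c_{[\alpha;\beta]}s_\alpha[X]s_\beta[X'].\]
By \eqref{e:gen} and the identity $\prod_P(1-(v/q)^{\deg P})=1-v$, we have
\begin{equation}\label{e:A}
\mathcal A(X,X')=\Omega[-\kappa(X_1+X'_1)]\prod_P\Omega[-X_dX'_d]
\int_{|w|=1}\Omega[-wX_d-\bar wX'_d]\,dw.
\end{equation}
Here $d=\deg P$, $dw$ is the Haar probability measure, and $X_d$ is obtained from $X$ by
replacing each variable $v$ by $(v/\sqrt q)^d$. This is the arithmetic factor of the ratios
conjecture \cite{CFZ}.

Suppose that $X$ and $X'$ are differences of sets of at most $k$ variables, all of modulus at
most $q^{1/8}$, and that $q\geqslant C$. In each Euler factor only terms of bidegree $(j,j)$
occur, and those of bidegree $(1,1)$ cancel. The factor is therefore $1+O_k(q^{-3d/2})$, and
\begin{equation}\label{e:Abound}
\mathcal A(X,X')\ll_k1.
\end{equation}
The Hall inner product of $\mathcal A$ with a pair of $k$-products is, up to sign, a Taylor
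coefficient of this function. By Lemma \ref{l:prod}(i) and Cauchy's inequality,
$c_\lambda\ll_k(4q^{-1/8})^{\|\lambda\|}$ for $\lambda\in\mathcal D$. In particular
\begin{equation}\label{e:csum}
\sum_{\lambda\in\mathcal D}|c_\lambda|\ll_k1.
\end{equation}
We put
\[\rho(g)=\sum_{\lambda\in\mathcal D,\ \|\lambda\|<n/4}c_\lambda\,\overline{s_\lambda(g)}.\]

\begin{theorem}\label{t:main}
Let $\delta=1/2500$. There is an absolute constant $C_0$ with the following property. Let
$k\geqslant1$, let $q\geqslant C_0^k$ be odd, and let $n\geqslant C_0k$. For all but at most
$q^{(1-\delta)n}$ primes $Q$ of degree $n$, for both parities, and for all $f\in\mathcal P$,
\begin{equation}\label{e:main}
\Big|\E_\chi f(\Theta_\chi)-\int_{U(N)}f(g)\rho(g)\,dg\Big|
\leqslant q^{-2\delta n}\|f\|_{L^2(U(N))}.
\end{equation}
\end{theorem}

\begin{proof}
There are at least $q^{n-1}$ characters of each parity. By Proposition \ref{p:fixed}, summed
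over both parities,
\[\sum_Q\ \sum_{\lambda\in\mathcal D,\ \|\lambda\|\geqslant n/4}
|\E_\chi s_\lambda(\Theta_\chi)|^2\leqslant C^{kn}q^{n+2-n/400}
\leqslant\tfrac12q^{(1-5\delta)n}.\]
So the inner sum is at most $\frac12q^{-4\delta n}$, with at most $q^{(1-\delta)n}$ exceptions.

If $\|\lambda\|<n/4$, the polynomials $F_1,F_2$ in \eqref{e:dir} are monic of degree less than
$n$. Then $\E_\chi\chi(F_1)\bar\chi(F_2)$ is $1$ if $F_1=F_2$, and has modulus at most
$q^{1-n}$ otherwise. Hence
$|\E_\chi s_\lambda(\Theta_\chi)-c_\lambda|\leqslant C^nq^{1-7n/8}$ for every $Q$. The
$s_\lambda$ are orthonormal, so \eqref{e:main} follows from the Cauchy--Schwarz inequality.
\end{proof}

\begin{remark}
Theorem \ref{t:main} says that the classes $\Theta_\chi$ are distributed like Haar measure
multiplied by a weight which accounts for the small primes. A model of this kind was proposed
by Sawin \cite{Sa24} for the characters ramified only at infinity.
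\end{remark}

\section{Dirichlet $L$-functions}\label{s:5}

In this section $k$, $q$ and $n$ are as in Theorem \ref{t:main}, with $C_0$ enlarged if
necessary, and $Q$ is any prime for which \eqref{e:main} holds.

\subsection{Ratios}
Let $R$ be as in \eqref{e:R}, with $a,b\leqslant k$ and with $k$ variables in each of $y$ and
$z$. Ratios with fewer denominators are obtained by setting some of these variables equal to
zero. The ratios conjecture predicts that $\E_\chi R(\Theta_\chi)$ is close to
\begin{equation}\label{e:M}
\mathcal M=\sum_S\omega_S^N\,\Omega[X_SX'_S]\,\mathcal A(X_S,X'_S).
\end{equation}
(We have kept the Euler factor at $Q$, which is $1+O(q^{-n})$.) This sum is
$(x_1\cdots x_a)^N$ times a symmetric function of $x$ with at most simple poles along
$x_i=x_j$. It is therefore holomorphic there. The same is true if $\mathcal A$ is replaced by
any of its homogeneous parts.

\begin{theorem}\label{t:ratios}
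Suppose that all $|x_i|=1$.

\textup{(i)} Every Taylor coefficient in $(y,z)$ of $\E_\chi R(\Theta_\chi)-\mathcal M$ of
total degree at most $kn$ is $O_k(q^{-\delta n})$.

\textup{(ii)} If $\eta>0$ and all $|y_i|,|z_i|\leqslant q^{-\eta}$, then
\[\E_\chi R(\Theta_\chi)=\mathcal M+O_{q,k,\eta}\big(q^{-\delta n}+q^{-k\eta n/2}\big).\]
\end{theorem}

The condition in (ii) means that the $L$-functions in the denominator are evaluated in
$\operatorname{Re}s\geqslant\frac12+\eta$. We first insert a character into \eqref{e:BG}.

\begin{lemma}\label{l:insert}
If $\lambda=[\alpha;\beta]$ and $l(\alpha)+l(\beta)+k\leqslant N$, then
\[\int_{U(N)}R(g)\overline{s_\lambda(g)}\,dg
=\sum_S\omega_S^N\,\Omega[X_SX'_S]\,s_\alpha[X_S]s_\beta[X'_S].\]
\end{lemma}

\begin{proof}
Adjoin to $y$ a set $Y$ of $l(\beta)$ variables, and to $z$ a set $Y'$ of $l(\alpha)$
variables. Then \eqref{e:BG} gives
\[\int_{U(N)}R(g)\frac{\Omega[Yg+Y'g^{-1}]}{\Omega[YY']}\,dg
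=\sum_S\omega_S^N\,\Omega[X_SX'_S]\,\Omega[X_SY']\,\Omega[X'_SY].\]
Compare the coefficients of $s_\beta(Y)s_\alpha(Y')$, using \eqref{e:gen} on the left and the
Cauchy identity on the right, and note that $\overline{s_{[\alpha;\beta]}}=s_{[\beta;\alpha]}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ratios}]
A Taylor coefficient of $R$ of degree at most $kn$ lies in $\mathcal P$ by Lemma
\ref{l:prod}(iii), and it is bounded by $2^{5kn}$ on $U(N)$. By Theorem \ref{t:main}, we may
replace $\E_\chi R(\Theta_\chi)$ in (i) by $\int R\rho$. By Lemma \ref{l:insert}, this
integral is \eqref{e:M} with $\mathcal A$ truncated to degrees less than $n/4$.

By \eqref{e:Abound}, the omitted part of $\mathcal A$ is $O_k((2q^{-1/8})^{n/4})$ when all
variables have modulus at most $2$. Choose distinct radii $r_i\in(1,2]$ depending only on $k$.
If $|x_i|=r_i^{\pm1}$ and $|y_i|,|z_i|\leqslant\frac12$, each term of
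$\mathcal M-\int R\rho$ is $O_k(C^{kn}q^{-n/32})$. By the maximum principle, the same bound
holds for their sum when $|x_i|=1$. Cauchy's inequality now gives (i).

For (ii) we show that $R(\Theta_\chi)$ and $\mathcal M$ have modulus at most $e^{o(n)}$ when
$|y_i|,|z_i|\leqslant q^{-\eta/4}$. For $\mathcal M$, the maximum principle with $r_i=1+i/n$
gives a bound polynomial in $n$. Taking logarithms in \eqref{e:L} gives the explicit formula
\begin{equation}\label{e:explicit}
\sum_{\deg f=m}\Lambda(f)\chi(f)=-q^{m/2}\tr\Theta_\chi^m-\kappa,
\end{equation}
where $\Lambda$ is the von Mangoldt function. So
$|\tr\Theta_\chi^m|\leqslant\min(N,q^{m/2}+1)$. It follows that
$\log|\mathcal L(x,\chi)|=o(n)$ uniformly on $|x|\leqslant c$, for each fixed $c<1$. If
$|x|=1$, then $|\mathcal L(x,\chi)|\leqslant c^{-N/2}|\mathcal L(cx,\chi)|$, and we may take
$c$ close to $1$. This proves the bound for $R(\Theta_\chi)$.

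Consequently, for $|y_i|,|z_i|\leqslant q^{-\eta}$ the terms of degree greater than $kn$
contribute at most $e^{o(n)}q^{-3k\eta n/4}$. The other terms are covered by (i).
\end{proof}

\subsection{Zeros}
Write the nontrivial zeros of $L(s,\chi)$, with multiplicity, as
$\frac12+2\pi i\gamma_j/(N\log q)$, where $j\in\mathbb Z$ and $\gamma_j\leqslant\gamma_{j+1}$.
Then $\gamma_{j+N}=\gamma_j+N$, and the $e^{2\pi i\gamma_j/N}$ are the eigenvalues of
$\Theta_\chi$. For a Schwartz function $\phi$ on $\mathbb R^{r-1}$, the $r$-level correlation
sum is
\[W_\phi(\Theta_\chi)=\frac1N\sum_{\substack{j_1,\dots,j_r\text{ distinct}\\
1\leqslant j_1\leqslant N}}\phi(\gamma_{j_2}-\gamma_{j_1},\dots,\gamma_{j_r}-\gamma_{j_1}).\]
The same formula defines $W_\phi$ on all of $U(N)$. The GUE hypothesis predicts the value
\[W_\phi^{\rm GUE}=\int_{\mathbb R^{r-1}}\phi(v_2,\dots,v_r)
\det_{1\leqslant i,j\leqslant r}\Big(\frac{\sin\pi(v_i-v_j)}{\pi(v_i-v_j)}\Big)
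\,dv_2\cdots dv_r,\qquad v_1=0.\]

\begin{theorem}\label{t:gue}
Let $r\geqslant2$, $\sigma\geqslant1$ and $k\geqslant2r\sigma$. If the Fourier transform of
$\phi$ is supported in $[-\sigma,\sigma]^{r-1}$, then
\[\E_\chi\big|W_\phi(\Theta_\chi)-W_\phi^{\rm GUE}\big|^2\longrightarrow0\qquad(n\to\infty),\]
uniformly in $Q$ and in the odd prime power $q\geqslant C_0^k$.
\end{theorem}

\begin{proof}
Remove the condition of distinctness by inclusion and exclusion, and apply Poisson summation.
This expresses $W_\phi(g)$ as a linear combination of products of at most $r$ traces
$\tr g^{m_i}$ with $\sum|m_i|\leqslant2r\sigma N$. For $m>0$, the power sum $p_m$ is a
combination of the products $h_{m-j}e_j$. By Lemma \ref{l:prod}(iii), the function
$|W_\phi-W_\phi^{\rm GUE}|^2$ lies in $\mathcal P$. Theorem \ref{t:main} and \eqref{e:csum}
give
\[\E_\chi\big|W_\phi(\Theta_\chi)-W_\phi^{\rm GUE}\big|^2
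\leqslant(\|\rho\|_2+1)\|W_\phi-W_\phi^{\rm GUE}\|_4^2
\ll_k\|W_\phi-W_\phi^{\rm GUE}\|_4^2,\]
the norms being taken on $U(N)$.

The right-hand side tends to zero by the classical theory. Under Haar measure the $\gamma_j$
form a determinantal process with kernel $\sin\pi v/(N\sin(\pi v/N))$, and
$W_\phi\to W_\phi^{\rm GUE}$ in probability; see \cite{KS,So}. The kernel is bounded by $1$,
so the number of $\gamma_j$ in a unit interval has bounded moments of every order. Hence
$W_\phi$ is bounded in $L^8$, and the convergence holds in $L^4$.
\end{proof}

\begin{remark}
Katz and Sarnak let $q\to\infty$ first and $n\to\infty$ afterwards. Since Theorem \ref{t:gue}
is uniform in $q$, the order of the limits is immaterial in our family. If the odd prime power
$q$ and the degree $n$ tend to infinity in any manner, then almost all $L(s,\chi)$ of prime
conductor have the GUE correlations of every order, for every compact Fourier support.
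\end{remark}

\subsection{Primes in arithmetic progressions}
For the pair correlation we can be more precise. Let
\[G(m,Q)=\sum_{\substack{c\bmod Q\\c\neq0}}
\Big|\sum_{\substack{f\text{ monic},\ \deg f=m\\f\equiv c}}\Lambda(f)-\frac{q^m}{q^n-1}\Big|^2.\]
The analogue of Hooley's conjecture \cite{Ho} is that $G(m,Q)\sim nq^m$; see \cite{KR}.

\begin{corollary}\label{c:hooley}
For $1\leqslant m\leqslant kn$ we have
\[\E_\chi|\tr\Theta_\chi^m|^2=\min(m,N)+O_k(1).\]
For $n\leqslant m\leqslant kn$ we have $G(m,Q)=q^m(n+O_k(1))$, and for
$5n/4\leqslant m\leqslant kn$,
\[G(m,Q)=q^m\Big(n-1-\frac1{q-1}+O(q^{-\delta n})\Big).\]
\end{corollary}

\begin{proof}
Multiply the Vandermonde determinant, with exponents $0,\dots,N-1$, by $|\tr g^m|^2$. Apart
from $N$ diagonal terms, this raises one exponent by $m$ and lowers another by $m$. The result
is zero unless the two exponents are interchanged, or both leave the interval $[0,N-1]$. Hence
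\[|\tr g^m|^2=\min(m,N)+\sum\pm s_\lambda(g),\]
where the sum is over distinct nonzero $\lambda\in\mathcal D$ with $\|\lambda\|>m-N$. The
first assertion follows from Theorem \ref{t:main} and \eqref{e:csum}. If $m\geqslant5n/4$,
none of these $\lambda$ occurs in $\rho$, and the mean is $N+O(n^2q^{-2\delta n})$.

By orthogonality and \eqref{e:explicit},
\[G(m,Q)=\frac1{q^n-1}\Big(\sum_{\chi\neq1}|q^{m/2}\tr\Theta_\chi^m+\kappa|^2+O(n^2)\Big),\]
where now both parities are included. The proportion of even characters is $1/(q-1)$, and the
remaining assertions follow.
\end{proof}

\end{document}
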